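# The Calderón problem with a power nonlinearity on arbitrary Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inverse problem for $-\Delta_gu+Vu+q|u|^{r-1}u=0$ on an arbitrary smooth compact manifold of dimension at least three, with Dirichlet data supported in an arbitrary open boundary patch. If the linear part is known, the local Dirichlet-to-Neumann map determines $q$ for every $r>1$. If $q$ has no zeros and $r\ne3,5,7$, it determines the manifold, $g$, $V$ and $q$ up to the natural gauge. If $r$ is not an odd integer, it suffices to measure the flux at one boundary point. The proofs combine the extension method for $L_p$-isometries with a new density theorem for products of four solutions.

## 1. Introduction

A *model* $(M,g,V,q)$ consists of a smooth compact connected Riemannian manifold of dimension $n\ge3$ with nonempty boundary, and real functions $V\in C^\infty(M)$, $q\in C(M)$. We assume that $0$ is not a Dirichlet eigenvalue of $P=-\Delta_g+V$. Fix $r>1$, write $[t]^r=|t|^{r-1}t$, and consider
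$$Pu+q[u]^r=0,\qquad u|_{\partial M}=f. \tag{1}$$
Let $\Gamma\subset\partial M$ be open and nonempty. For small real $f\in C_c^\infty(\Gamma)$ there is a unique small solution $u_f$. We consider two kinds of data:

- the *local Dirichlet-to-Neumann (DN) map* $f\mapsto \partial_\nu u_f\,dS_g|_\Gamma$;
- the *one-point data* $f\mapsto\partial_\nu u_f(z)$, for one fixed $z\in\partial M$.

Two models *share* $\Gamma$ if their patches are identified by a diffeomorphism. Their data *agree* if they agree at $\varepsilon f$ for each $f$ and all sufficiently small $\varepsilon>0$.

### Previous results

In Euclidean domains, local data determine $q$ (Krupchyk–Uhlmann [13], Lassas–Liimatainen–Lin–Salo [15], Liimatainen–Lin–Salo–Tyni [18]). For integer powers, Salo and Tzou [21] showed that one-point data suffice.

For $n\ge3$, the corresponding theorems on manifolds assume a known metric of special form. The main case is a metric conformal to a product on $\mathbb R\times M_0$, with Dirichlet data on the whole boundary. See Lassas–Liimatainen–Lin–Salo [14], Feizmohammadi–Oksanen [7], Feizmohammadi–Liimatainen–Lin [6], and [18, 21]. In particular, [14] proves completeness of products of four harmonic functions for product metrics. Busch, Liimatainen and Uhlmann [2] recently proved completeness of products of two solutions, with local data, in real-analytic backgrounds. On general manifolds there are rigidity results and results for particular classes of nonlinearities [3, 5]. To my knowledge, uniqueness for (1) on a general smooth manifold was open for every $r$, even with known metric and full data.

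For the linear equation, Cârstea, Liimatainen, Lin and Trad [4] recover real-analytic $(M,g,V)$ up to gauge from the local DN map. As reported in [2, 4], OpenAI has announced the recovery of smooth metrics from the local DN map of the linear equation without potential. That announcement is not used in our proofs. Linear uniqueness says nothing about $q$, and it does not apply to one-point data.

### New results

Two models sharing $\Gamma$ are *gauge equivalent* if there are a diffeomorphism $\Phi:M_1\to M_2$, a positive $h\in C^\infty(M_1)$ and a constant $c>0$ such that $\Phi|_\Gamma=\mathrm{id}$, $h|_\Gamma=1$ and, with $\kappa=c\,h^{4/(n-2)}$,
$$\Phi^*g_2=\kappa g_1,\qquad \kappa\,V_2\circ\Phi=\frac{P_1h}{h},\qquad \kappa\,q_2\circ\Phi=h^{r-1}q_1. \tag{2}$$
In that case $u_f^1=h\,(u_f^2\circ\Phi)$, and hence
$$(\partial_\nu u_f^2)\circ\Phi=\kappa^{-1/2}h^{-1}\big(\partial_\nu u_f^1-f\,\partial_\nu h\big)\quad\text{on }\partial M_1. \tag{3}$$

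**Theorem A (unknown manifold).** Let two models share $\Gamma$, and suppose that neither $q_j$ vanishes on a nonempty open set.

(a) Suppose that $r$ is not an odd integer, and let $z_j\in\partial M_j$. The one-point data agree if and only if the models are gauge equivalent with $\Phi(z_1)=z_2$, $(\kappa^{1/2}h)(z_1)=1$, and $\partial_\nu h(z_1)=0$ in case $z_1\in\Gamma$.

(b) Suppose that $r\notin\{3,5,7\}$. If $r$ is an odd integer, suppose also that neither $q_j$ changes sign. The local DN maps agree if and only if the models are gauge equivalent with $c=1$ and $\partial_\nu h|_\Gamma=0$.

If $V_1=V_2=0$, then $h$ is harmonic. It follows that $h=\kappa=1$ in (b), and also in (a) when $\Gamma=\partial M_1$. So $\Phi$ is then an isometry and $q_1=q_2\circ\Phi$. For example, the flux of $\Delta_gu=|u|u$ at a single boundary point determines $(M,g)$.

**Theorem B (known linear part).** Fix $(M,g,V)$ and $\Gamma$. For every $r>1$, the local DN map determines $q\in C(M)$. For $r\neq3$, the one-point data at any $z\in\partial M$ determine $q$.

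Let $v_f$ denote the solution of $Pv=0$ with boundary value $f$.

**Theorem C (products of four solutions).** If $F\in L^1(M)$ and $\int_M F\,v_{f_1}v_{f_2}v_{f_3}v_{f_4}=0$ for all $f_i\in C_c^\infty(\Gamma)$, then $F=0$.

Section 5 adds two complements, on nonnegative Dirichlet data and on smooth nonlinearities.

We do not recover an unknown manifold for $r=3,5,7$. When $V=0$, those cases would follow from Theorem B and the announced linear result. The nonlinearity $qu^2$, unlike $q|u|u$, is not covered.

### Method

Koldobsky [12] classified the isometries between $L_p$-spaces of solutions of constant-coefficient equations in two steps. First, the extension theorem of Plotkin and Hardin [19, 9] (see also Rudin [20]) shows that an isometry is a weighted composition operator when $p$ is not an even integer. Second, a weighted composition operator that preserves solutions must come from a conformal map.

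Our starting point is that the nonlinear DN map determines $\int q|v_f|^{r+1}$. For positive $q_j$, equal data therefore make $v_f^1\mapsto v_f^2$ an isometry of weighted $L_{r+1}$-spaces. Sections 3 and 4 carry out Koldobsky's two steps in the signed form needed for one-point data. Representing points by values of solutions is the Poisson embedding of [16], used projectively in [4]. For even exponents we replace the extension theorem by Theorem C, which is proved independently in Section 6.

## 2. Preliminaries

Integrals are taken with respect to Riemannian volume, and $M^\circ$ is the interior. We use standard elliptic regularity. We also use unique continuation: a solution of $Pw=0$ on a connected open set is zero if it vanishes on an open subset, or has zero Cauchy data on an open piece of the boundary.

Let $G$ be the Dirichlet inverse of $P$. It maps $L^s$ to $C^1(M)$ for $s>n$, and its kernel is smooth on $M\times M$ off the diagonal. Comparing $v_f$ with the harmonic extension of $f$ gives $\sup|v_f|\le C\sup|f|$.

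The contraction principle applied to $u=\varepsilon v_f-G(q[u]^r)$ gives
$$u_{\varepsilon f}=\varepsilon v_f-\varepsilon^rG(q[v_f]^r)+O(\varepsilon^{2r-1})\quad\text{in }C^1(M). \tag{4}$$
Green's formula gives $\int_{\partial M}f'\,\partial_\nu G\phi\,dS=-\int_M v_{f'}\phi$. By $L^s$ duality, there is $w_z\in L^1(M)$ with $\partial_\nu G\phi(z)=-\int_M w_z\phi$. Testing with $\phi=P\chi$, where $\chi|_{\partial M}=0$, shows that $Pw_z=0$ in $M^\circ$ and $w_z\not\equiv0$.

Thus, if the data of two models agree, their linear data agree and
$$\int_{M_1}q_1w_1[v_f^1]^r=\int_{M_2}q_2w_2[v_f^2]^r\qquad(f\in C_c^\infty(\Gamma)). \tag{5}$$
Here $w_j=w_{z_j}$ for one-point data. For DN maps, $w_j=v^j_{f'}$ with any nonzero $f'\in C_c^\infty(\Gamma)$. In both cases $w_j\ne0$ on a dense open set.

**Lemma 1.** Let $Z\subset M$ be finite, and let $\Gamma'\subset\Gamma$ be open and nonempty with $\overline{\Gamma'}\cap Z=\emptyset$. By a choice of $f\in C_c^\infty(\Gamma')$ one can prescribe, independently at the points of $Z$:

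- at an interior point, any 2-jet of $v_f$ that satisfies the equation at that point;
- at a boundary point, the value and the tangential differential of $\partial_\nu v_f$.

*Proof.* Solve the Cauchy problem in formal power series at each point of $Z$ and apply Borel's lemma. This gives $u\in C^\infty(M)$ with the prescribed jets, with $u|_{\partial M}=0$, and with $Pu$ vanishing to infinite order on $Z$.

Let $\lambda$ be a linear functional of the 2-jets on $Z$ that annihilates all these $v_f$. By finite-dimensional duality, it suffices to show that $\lambda(u)=0$.

The function $w(y)=\lambda(G(\cdot,y))$ solves $Pw=0$ off $Z$ and vanishes on $\partial M\setminus Z$. The Poisson formula gives $\partial_\nu w=0$ on $\Gamma'$, so $w=0$ off $Z$. Hence $\lambda(G\phi)=0$ for smooth $\phi$ vanishing near $Z$. By continuity of $G$ on $C^\infty(M)$, the same holds for $\phi$ vanishing to infinite order on $Z$. Take $\phi=Pu$. ∎

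## 3. The extension step

Fix two models sharing $\Gamma$. Call $x\in M_1^\circ$ and $y\in M_2^\circ$ *matched* if the functionals $f\mapsto v_f^1(x)$ and $f\mapsto v_f^2(y)$ are proportional on $C_c^\infty(\Gamma)$.

**Proposition 2.** Let $m_j$ be real, continuous and integrable on $M_j^\circ$. Assume one of the following.

(i) The number $r$ is not an odd integer, and $\int m_1[v_f^1]^r=\int m_2[v_f^2]^r$ for all $f\in C_c^\infty(\Gamma)$.

(ii) The number $p\ge10$ is an even integer, $m_j\ge0$, and $\int m_1(v_f^1)^p=\int m_2(v_f^2)^p$ for all $f\in C_c^\infty(\Gamma)$.

Then almost every point of $\{m_1\ne0\}$ is matched with a point of $\{m_2\neq0\}$, and vice versa.

*Proof.* Choose $f_1,f_2,\dots$ with uniformly dense span in $C_c^\infty(\Gamma)$, scaled so that $|v^j_{f_i}|\le2^{-i}$ for $j=1,2$. Put
$$E_j(x)=(v^j_{f_i}(x))_{i\ge1}\in\ell^2,\qquad \theta_j=E_j/|E_j|.$$
By Lemma 1, $E_j\neq0$ on $M_j^\circ$, and $\iota_j(x,\pm)=\pm\theta_j(x)$ is a continuous injection of $M_j^\circ\times\{\pm\}$ into the unit sphere. Points $x,y$ are matched exactly when $\theta_1(x)=\pm\theta_2(y)$.

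Let $\mu_j$ be the image under $\iota_j$ of the measure with density $\pm m_j|E_j|^r$ in case (i), and with density $m_j|E_j|^p$ in case (ii). We claim that $\mu_1=\mu_2$.

*Case (i).* The odd measure $\mu=\mu_1-\mu_2$ satisfies
$$\int[a\cdot\theta]^r\,d\mu(\theta)=0\quad\text{for all finitely supported }a. \tag{6}$$
The Fourier transform of $[t]^r$ is odd and homogeneous of degree $-1-r$. Away from $0$ it is therefore a multiple of $\operatorname{sgn}(t)|t|^{-1-r}$. The multiple is nonzero, because $[t]^r$ is not a polynomial. By the Fourier slice formula there is $\gamma\ne0$ such that, for odd $\phi\in C_c^\infty(\mathbb R^k\setminus0)$ and $\xi\in\mathbb R^k$,
$$\int_{\mathbb R^k}\hat\phi(a)[a\cdot\xi]^r\,da=\gamma\int_0^\infty\phi(t\xi)\,t^{-1-r}\,dt .$$

Take $\phi(y)=\beta(|y|)\sin(b\cdot y/|y|)$, with $\beta\in C_c^\infty(0,\infty)$ nonnegative and nonzero. Let $\pi_k$ be the projection onto the first $k$ coordinates. Then (6) and Fubini's theorem give
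$$\int|\pi_k\theta|^r\sin\Big(\frac{b\cdot\pi_k\theta}{|\pi_k\theta|}\Big)\,d\mu(\theta)=0,$$
where the integrand is zero when $\pi_k\theta=0$. Letting $k\to\infty$ gives $\int\sin(b\cdot\theta)\,d\mu=0$ for every finitely supported $b$. The cosine integrals vanish because $\mu$ is odd. So all finite-dimensional marginals of $\mu$ vanish, and $\mu=0$.

*Case (ii).* Let $\sigma_j$ be the measure on $M_j^\circ$ with density $m_j|E_j|^p$. A *form* will mean a real homogeneous polynomial in finitely many coordinates. By polarization,
$$\int A(\theta_1)\,d\sigma_1=\int A(\theta_2)\,d\sigma_2 \tag{7}$$
for forms $A$ of degree $p$. Multiplying by powers of $|\pi_k\theta|^2$ and letting $k\to\infty$, we obtain (7) in all even degrees up to $p$.

Quartic forms in $\theta_j$ are dense in $L^2(\sigma_j)$. Indeed, let $H$ be orthogonal to them. The function $F=Hm_j|E_j|^{p-4}$ is integrable by Cauchy–Schwarz, since $p\ge8$. It annihilates all products of four solutions, so $F=0$ by Theorem C.

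By (7) in degree 8, the map $A(\theta_1)\mapsto A(\theta_2)$ on quartic forms extends to a unitary $W:L^2(\sigma_1)\to L^2(\sigma_2)$. Taking $A=|\pi_k\theta|^4$ and letting $k\to\infty$ gives $W1=1$.

Now apply (7) in degree 10 to $QAB$, with $Q$ quadratic and $A,B$ quartic. By density, the bounded multiplication operators satisfy $W\,Q(\theta_1)=Q(\theta_2)\,W$. Applying products of these operators to $1$ proves (7) in every even degree. The odd moments of $\mu_j$ vanish by symmetry. So the finite-dimensional marginals of $\mu_1$ and $\mu_2$, which are compactly supported, have equal moments. Hence $\mu_1=\mu_2$.

*Conclusion.* The measure $\mu_2$ is carried by the $\sigma$-compact set $K=\pm\theta_2(\{m_2\ne0\})$. If $L\subset M_1^\circ$ is compact and $\theta_1(L)\cap K=\emptyset$, then injectivity of $\iota_1$ gives
$$\int_Lm_1|E_1|^s=\mu_1(\theta_1(L))=0,$$
where $s=r$ in case (i) and $s=p$ in case (ii). Thus $m_1=0$ almost everywhere outside $\theta_1^{-1}(K)$. The other direction is symmetric. ∎

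## 4. From matched points to a conformal map

**Proposition 3.** Suppose that the points having a match are dense in $M_1$ and in $M_2$. Then there are $\Phi,h,c$ as in the definition of gauge equivalence that satisfy the first two identities in (2). Moreover $v_f^1=h\,(v_f^2\circ\Phi)$ for all $f\in C_c^\infty(\Gamma)$.

*Proof.* **Step 1: a homeomorphism.** Let $\mathcal R\subset M_1\times M_2$ be the closure of the set of matched pairs. By compactness it projects onto both factors.

Let $\varrho_j$ be a boundary defining function of $M_j$. For $\Gamma'\Subset\Gamma$ and $f\in C_c^\infty(\Gamma')$, the function $\hat v_f^j=v_f^j/\varrho_j$ is smooth on $M_j\setminus\overline{\Gamma'}$. By Lemma 1, the functionals $e^j_x:f\mapsto\hat v^j_f(x)$ on $C_c^\infty(\Gamma')$, for $x\notin\overline{\Gamma'}$, are nonzero and pairwise nonproportional.

Proportionality is a closed condition. So $e_x^1$ and $e_y^2$ are proportional whenever $(x,y)\in\mathcal R$ and $\overline{\Gamma'}$ avoids $x$ and $y$. If $(x,y),(x,y')\in\mathcal R$, choose $\overline{\Gamma'}$ avoiding all three points to get $y=y'$. The same argument applies with the factors exchanged. Hence the compact set $\mathcal R$ is the graph of a homeomorphism $\Phi$. By invariance of domain, $\Phi$ preserves interiors and boundaries.

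Suppose that $x\in\Gamma$ and $y=\Phi(x)\ne x$. Choose $f$ with $f(x)=1$ that vanishes near $y$. Choose $f'$ vanishing near $x$ and $y$, with $\hat v^2_{f'}(y)\ne0$. Matched pairs $(x',y')$ satisfy
$$v^1_f(x')\,\hat v^2_{f'}(y')=v^1_{f'}(x')\,\hat v^2_f(y').$$
As $(x',y')\to(x,y)$, the left side has a nonzero limit and the right side tends to $0$. This contradiction proves $\Phi|_\Gamma=\mathrm{id}$.

**Step 2: the interior.** Each interior point $x$ is matched with $\Phi(x)$. So $v_f^1=h\,(v_f^2\circ\Phi)$ on $M_1^\circ$, with $h$ nowhere zero and independent of $f$.

By Lemma 1, suitable quotients $v^2_{f_i}/v^2_{f_0}$, $1\le i\le n$, are coordinates near any given interior point. Their pullbacks are the smooth functions $v^1_{f_i}/v^1_{f_0}$. So $\Phi$ is smooth in the interior, and so are $\Phi^{-1}$ and $h$. Since $v_f^1=v_f^2=f$ on $\Gamma$, the function $h$ tends to $1$ at $\Gamma$. By connectedness, $h>0$.

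The operators $u\mapsto P_1(h\,(u\circ\Phi))$ and $u\mapsto (P_2u)\circ\Phi$ both annihilate every $v_f^2$. At each point, the 2-jets of these functions fill the kernel of the second operator, by Lemma 1. Hence
$$P_1(h\,(u\circ\Phi))=\kappa h\,(P_2u)\circ\Phi \tag{8}$$
for some function $\kappa$ and all $u$.

The second-order terms give $\Phi^*g_2=\kappa g_1$, so $\kappa$ is smooth and positive. Since $\kappa\Delta_{\kappa g}=\Delta_g+\frac{n-2}2\langle d\log\kappa,d\,\cdot\,\rangle$, the first-order terms give $2\,d\log h=\frac{n-2}{2}\,d\log\kappa$. Thus $\kappa=c\,h^{4/(n-2)}$. Taking $u=1$ gives the identity for $V_2$.

**Step 3: smoothness up to the boundary.** Let $x\in\partial M_1$ and $y=\Phi(x)$, and take $\overline{\Gamma'}$ avoiding both. Choose $f_0,\dots,f_{n-1}\in C_c^\infty(\Gamma')$ so that the functions
$$t_i^j=\hat v^j_{f_i}/\hat v^j_{f_0},\qquad 1\le i\le n-1,$$
have nonzero denominator and independent differentials, at $x$ for $j=1$ and at $y$ for $j=2$. For each $j$ this amounts to the nonvanishing of a polynomial in $(f_0,\dots,f_{n-1})$, which is nontrivial by Lemma 1. So both conditions can be met at once.

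Let $N_j$ be a smooth local unit vector field orthogonal to all $\nabla t_i^j$. At interior points near $x$ we have $t_i^2\circ\Phi=t_i^1$. Conformality gives
$$\kappa=\frac{|dt_1^1|^2}{|dt_1^2|^2\circ\Phi},\qquad d\Phi(\nabla t_i^1)=\kappa\,\nabla t_i^2,\qquad d\Phi(N_1)=\pm\kappa^{1/2}N_2,$$
with a constant sign on a half-ball.

In coordinates, therefore, $d\Phi(x')$ is a function of $(x',\Phi(x'))$ that is smooth up to both boundaries. By induction, so is every derivative of $\Phi$. As $\Phi$ is continuous up to the boundary, it is smooth there. The same holds for $\Phi^{-1}$. The formula for $\kappa$ shows that $\kappa$ and $h$ are smooth and positive on $M_1$. ∎

## 5. Proofs of Theorems A and B

*Proof of Theorem B.* Here $w_1=w_2=w$ in (5). If $r$ is not an odd integer, apply Proposition 2(i) with $m_1=(q_1-q_2)w$ and $m_2=0$. It gives $m_1=0$, so $q_1=q_2$.

Let $r$ be an odd integer, and fix $f_0\ne0$. For DN maps, (5) with $f'=f$ gives $\int(q_1-q_2)v_f^{r+1}=0$. Polarize and apply Theorem C to $F=(q_1-q_2)v_{f_0}^{r-3}$. For one-point data and $r\ge5$, polarize (5) and use $F=(q_1-q_2)w_zv_{f_0}^{r-4}$. The extra factors are nonzero on a dense set, so $q_1=q_2$. ∎

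*Proof of Theorem A.* Sufficiency follows from (3). Suppose that the data agree.

If $r$ is not an odd integer, apply Proposition 2(i) with $m_j=q_jw_j$. If $r\ge9$ is odd, (5) with $f'=f$ shows that $q_1$ and $q_2$ have the same sign. Then apply Proposition 2(ii) with $p=r+1$ and $m_j=|q_j|$. In both cases $\{m_j\ne0\}$ is open and dense, so Proposition 3 applies.

Put $\tilde q=\kappa h^{1-r}\,q_2\circ\Phi$. The model $(M_1,g_1,V_1,\tilde q)$ is gauge equivalent to the second model, so (3) holds for this pair. We compare the terms of order $\varepsilon$ in the data.

In case (a), put $z'=\Phi^{-1}(z_2)$ and $\alpha=(\kappa^{-1/2}h^{-1})(z')$. Then
$$\partial_\nu v_f^1(z_1)=\alpha\big(\partial_\nu v_f^1(z')-f(z')\,\partial_\nu h(z')\big).$$
Lemma 1, with $f$ supported away from $z_1$ and $z'$, forces $z'=z_1$ and $\alpha=1$. General $f$ then gives $\partial_\nu h(z_1)=0$ if $z_1\in\Gamma$.

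In case (b), we get $\partial_\nu v_f^1=c^{(n-2)/2}(\partial_\nu v_f^1-f\,\partial_\nu h)$ on $\Gamma$. The same argument gives $c=1$ and $\partial_\nu h|_\Gamma=0$.

By (3), the models $(M_1,g_1,V_1,\tilde q)$ and $(M_1,g_1,V_1,q_1)$ now have the same data. Theorem B gives $\tilde q=q_1$. ∎

**Complement 1 (nonnegative data).** *If $r\notin\mathbb N$ and $V_j\ge0$, Theorems A and B hold with the data restricted to $f\ge0$.* The question of using only nonnegative data was raised in [18, after Theorem 1.1].

*Proof.* The proofs above use only the linear data and (5). The linear data extend to all $f$ by linearity. To extend (5), fix $f$ and choose a nonzero $f_0\in C_c^\infty(\Gamma)$ with $f_0\ge|f|$. By the maximum principle, $v^j_{f_0}>0$ and $|v^j_f|\le v^j_{f_0}$ in the interior.

Apply (5) to $f_0+tf$ for $|t|<1$, and expand in $t$. No coefficient $\binom rk$ vanishes. So the images of the measures $q_jw_j(v^j_{f_0})^r\,d\mathrm{vol}$ under $v^j_f/v^j_{f_0}$ have equal moments. They are supported in $[-1,1]$, so they are equal. Integrating $[\,\cdot\,]^r$ against them gives (5) for $f$. ∎

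**Complement 2 (smooth nonlinearities).** *Let $a_1,a_2\in C^\infty(M\times\mathbb R)$ satisfy $a_j=O(t^2)$ and $a_1-a_2=O(t^3)$. If the equations $Pu+a_j(x,u)=0$ have the same local DN map, then $a_1-a_2$ vanishes to infinite order at $t=0$.*

*Proof.* Suppose that $a_1-a_2=b(x)t^m+O(t^{m+1})$ with $m\ge3$. As in (4), $u^1_{\varepsilon f}-u^2_{\varepsilon f}=-\varepsilon^mG(bv_f^m)+O(\varepsilon^{m+1})$ in $C^1$. So $\int bv_f^{m+1}=0$, and Theorem C gives $b=0$ as above. Induct on $m$. ∎

## 6. Proof of Theorem C

We construct four solutions whose product is a Gaussian peak. They come from four Carleman weights whose gradients form a tetrahedron and whose sum has a strict maximum. This is where $n\ge3$ is essential.

### 6.1. Reduction to a local statement

Enlarge $M$ across a small disc compactly contained in $\Gamma$. This gives a compact connected manifold $N$ with smooth boundary. Extend $g$ and $V$ smoothly, extend $F$ by zero, and fix a ball $O\Subset N^\circ\setminus M$.

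We may assume that $P$ has a Dirichlet inverse $G_N$ on $N$. Indeed, add $t\chi$ to $V$, where $\chi\in C_c^\infty(O)$ is nonnegative and nonzero. By min–max and unique continuation, every eigenvalue is strictly increasing in $t$. So no eigenvalue is zero for small $t>0$.

Let $\Omega$ be the component of $N^\circ\setminus\operatorname{supp}F$ that contains $O$. We claim that
$$\int_NF\prod_{j=1}^4G_N\phi_j=0\qquad\text{for all }\phi_j\in C_c^\infty(\Omega;\mathbb C). \tag{9}$$
For $\phi_j$ supported in $O$, this is the hypothesis. With three of the $\phi_j$ fixed, the left side is a distribution in the fourth, and it solves $Pw=0$ in $\Omega$. Unique continuation in each slot in turn proves (9).

If $\Omega=N^\circ$, we are done. Otherwise, expanding a coordinate ball inside $\Omega$ until it touches $\partial\Omega$ gives a point $x_*\in N^\circ\cap\operatorname{supp}F$ on the boundary of a coordinate ball $B_0\subset\Omega$. We will show that $F=0$ almost everywhere near $x_*$, which is a contradiction.

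### 6.2. Four weights

Call a smooth real function $\varphi$ *pseudoconvex at* $x\in N$ if $d\varphi(x)\ne0$ and its Hessian has positive trace on every 2-plane containing $\nabla\varphi(x)$. If $x\in\partial N$, we also require $\partial_\nu\varphi(x)<0$, where $\nu$ is the outward normal.

This condition is open in $(x,\varphi,g)$. It is also conformally invariant. Indeed, replacing $g$ by $e^{2a}g$ adds $\langle da,d\varphi\rangle g-da\otimes d\varphi-d\varphi\otimes da$ to the Hessian, and this tensor has trace zero on such planes.

Pseudoconvexity is Hörmander's sub-ellipticity condition for $\Delta_g$. We use the classical local Carleman estimate of Hörmander (interior) and Lebeau–Robbiano (boundary); see [17, Chapter 3].

> If $\varphi$ is pseudoconvex at $x$, there are a neighbourhood $U$ of $x$ and constants $C,\tau_0$ such that
> $$\tau^3\|e^{\tau\varphi}u\|_{L^2}^2+\tau\|e^{\tau\varphi}\nabla u\|_{L^2}^2\le C\|e^{\tau\varphi}Pu\|_{L^2}^2 \tag{10}$$
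> for $\tau\ge\tau_0$ and all smooth $u$ supported in $U$ that vanish on $\partial N$.

A *weight* is a function that, near each point, is the maximum of finitely many smooth functions pseudoconvex at that point. Since $e^{2\tau\max_i\varphi_i}$ is comparable to $\sum_ie^{2\tau\varphi_i}$, estimate (10) also holds locally for weights. Using several functions to avoid critical points is an idea of Burq [1].

**Lemma 4.** There are concentric coordinate balls $\omega\Subset B\subset B_0$ with $x_*\in\partial B$, and weights $\varphi_1,\dots,\varphi_4$ on a neighbourhood of $N\setminus\omega$, with the following properties.

1. Each $\varphi_j$ is smooth and pseudoconvex near $x_*$. The covectors $d\varphi_j(x_*)$ are the vertices of a regular tetrahedron centred at $0$.
2. The sum $\Sigma=\sum_j\varphi_j$ vanishes at $x_*$, has negative definite Hessian there, and is negative elsewhere on $N\setminus\omega$.

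*Proof.* **Step 1: a Euclidean model.** Let $\ell_1,\dots,\ell_4\in\mathbb R^3\subset\mathbb R^n$ be the unit vertices of a regular tetrahedron. Then $\sum_j\ell_j=0$ and $\sum_j(\ell_j\cdot Y)^2\le\frac43|Y|^2$. On $\{|X|\le3\}$, put $Y=X+e_n$ and
$$Q_j(X)=\ell_j\cdot Y+\sigma\big(5(\ell_j\cdot Y)^2-2|Y|^2\big).$$
On a plane containing a unit vector $e$, the Hessian of $Q_j$ has trace at least $\sigma(10(\ell_j\cdot e)^2-8)$. Also $\nabla Q_j=\ell_j+O(\sigma)$. So we can fix $\sigma>0$ such that each $Q_j$ is pseudoconvex at every point with $|X|\le3$, for the Euclidean metric on $\mathbb R^n$. Moreover,
$$\sum_jQ_j\le-\tfrac43\sigma|Y|^2. \tag{11}$$

**Step 2: creating a local minimum at $X=0$.** Choose unit vectors $b_j\perp\nabla Q_j(0)$. Choose $\chi\in C_c^\infty(\{|X|<\frac12\})$ with $0\le\chi\le1$ and $\chi=1$ for $|X|\le\frac14$. Put
$$Q_j^\pm=Q_j+\chi\,\big(\epsilon|X|^{1/2}\pm\epsilon^{1/2}\,b_j\cdot X\big),\qquad \tilde Q_j=\max(Q_j^+,Q_j^-).$$
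We claim that, for small $\epsilon$, the function $Q_j^\pm$ is pseudoconvex at every $X\ne0$ where it equals $\tilde Q_j$.

The Hessian of $|X|^{1/2}$ has one eigenvalue $-\frac14|X|^{-3/2}$, and the others equal $\frac12|X|^{-3/2}$. Its trace on any 2-plane is therefore at least $\frac14|X|^{-3/2}$. There are three regions.

- For $|X|\ge\frac14$, the perturbation of $Q_j$ is small in $C^2$.
- For $\epsilon\le|X|\le\frac14$, the gradient changes by $O(\epsilon^{1/2})$, and the trace of the Hessian on each plane increases.
- For $0<|X|\le\epsilon$, the trace on every plane is at least $\frac14\epsilon^{-1/2}-C>0$. Where $Q_j^\pm=\tilde Q_j$ we have $\pm b_j\cdot X\ge0$. There $\pm b_j\cdot\nabla Q_j^\pm\ge\epsilon^{1/2}-C\epsilon>0$, so the gradient is nonzero.

This proves the claim. By (11), we can fix $\epsilon$ so small that also $\sum_j\tilde Q_j<0$ on $\{|X|\le\frac12\}$.

Near $0$ we have $\tilde Q_j(X)\ge\tilde Q_j(0)+\epsilon|X|^{1/2}-C|X|$, so $0$ is a strict local minimum of each $\tilde Q_j$. Choose first $t_2\in(0,\frac14)$, then constants $k_j$, then $t_1\in(0,t_2)$, such that
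$$\sum_j\max_{|X|\le t_2}\tilde Q_j<0,\qquad \max_{|X|\le t_1}\tilde Q_j<k_j<\min_{|X|=t_2}\tilde Q_j. \tag{12}$$

**Step 3: transfer to $N$.** Take coordinates $x$ centred at $x_*$ in which $g(x_*)$ is the identity and $e_n$ is the inner normal of $B_0$. For small $s$, the ball $B=\{|x-se_n|<s\}$ lies in $B_0$. Let $\omega=\{|x-se_n|<s/2\}$, and use the inverted coordinate
$$X=\frac{s\,(x-se_n)}{|x-se_n|^2}.$$
Then $X(x_*)=-e_n$, and $|X|\le2$ outside $\omega$.

As $s\to0$, the metric $s^{-2}|X|^4g$ converges smoothly to $|dX|^2$ on $\{t_1\le|X|\le3\}$. By conformal invariance and openness, we can fix $s$ such that each $Q_j^\pm$ is pseudoconvex for $g$ on the compact part of this annulus where it equals $\tilde Q_j$.

There is a function $\psi\in C^\infty(N)$ that is pseudoconvex on $N\setminus\omega$, by the construction of Fursikov and Imanuvilov [8]. Take a Morse function $\psi_0$, positive in $N^\circ$ and vanishing simply on $\partial N$. Move its critical points into $\omega$ by a diffeomorphism supported in $N^\circ$, and put $\psi=e^{\lambda\psi_0}$ with $\lambda$ large.

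For small $\delta>0$, define
$$\varphi_j=\begin{cases}\tilde Q_j&\text{where }t_2\le|X|<3,\\ \max(\tilde Q_j,\;k_j+\delta\psi)&\text{where }t_1\le|X|\le t_2,\\ k_j+\delta\psi&\text{on }N\setminus\{|x-se_n|<s/t_1\}.\end{cases}$$
By (12), the formulas agree near both interfaces, so $\varphi_j$ is a weight. In the last two regions $\varphi_j\le\max_{|X|\le t_2}\tilde Q_j$, so $\Sigma<0$ there. The remaining assertions follow from (11), the choice of $\epsilon$, and the equality $\tilde Q_j=Q_j$ for $|X|\ge\frac12$. ∎

### 6.3. Gaussian solutions

**Lemma 5.** Let $\varphi$ be a weight near $N\setminus\omega$. For large $\tau$ and $H\in C_c^\infty(N^\circ\setminus\overline\omega)$, there is $R\in C^\infty(N)$ with $R|_{\partial N}=0$, $PR-H\in C_c^\infty(B)$ and
$$\sup_{N\setminus B}|e^{-\tau\varphi}R|\le C\tau^{n/2}\sup|e^{-\tau\varphi}H|.$$
The constant $C$ is independent of $\tau$ and $H$.

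*Proof.* Patch (10) with a partition of unity and absorb the first-order commutators. For large $\tau$ this gives $\|e^{\tau\varphi}u\|_{L^2}\le\|e^{\tau\varphi}Pu\|_{L^2}$ for all smooth $u$ vanishing on $\partial N\cup\omega$.

By Hahn–Banach, there is $R_0\in L^2(N\setminus\omega)$ with $\int R_0Pu=\int Hu$ for these $u$, and with $\|e^{-\tau\varphi}R_0\|_{L^2}\le\|e^{-\tau\varphi}H\|_{L^2}$. It is smooth in $N^\circ\setminus\overline\omega$.

Take $\chi$ vanishing near $\overline\omega$ with $1-\chi\in C_c^\infty(B)$, and put $R=\chi R_0$. For every smooth $u$ vanishing on $\partial N$,
$$\int R\,Pu=\int(\chi H+[P,\chi]R_0)\,u.$$
Hence $R=G_N(\chi H+[P,\chi]R_0)$. This gives all assertions except the bound.

For $x\in N\setminus B$, let $D$ be the ball in $N$ of radius $1/\tau$ about $x$. For large $\tau$ we have $PR=H$ on $D$. The local elliptic estimate, in the interior or at a Dirichlet boundary, gives
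$$|R(x)|\le C\big(\tau^{n/2}\|R\|_{L^2(D)}+\sup\nolimits_D|H|\big).$$
Since $\varphi$ is Lipschitz, $\tau\varphi$ has bounded oscillation on $D$. The bound follows. ∎

The next lemma uses Hörmander's complex-phase construction [10].

**Lemma 6.** Let $\varphi$ be as in Lemma 5, and suppose that it is smooth and pseudoconvex near $x_0\in N^\circ\setminus\overline\omega$. Let $\xi\perp d\varphi(x_0)$ with $|\xi|=|d\varphi(x_0)|$. Then there are $\phi_\tau\in C_c^\infty(B;\mathbb C)$ such that
$$G_N\phi_\tau=a\,e^{\tau\Psi}+O(\tau^{-1}e^{\tau\varphi})\quad\text{uniformly on }N\setminus B.$$
Here $a$ and $\Psi$ are smooth and independent of $\tau$, the function $a$ is supported near $x_0$, and
$$a(x_0)=1,\quad \Psi(x_0)=\varphi(x_0),\quad d\Psi(x_0)=d\varphi(x_0)+i\xi,\quad \operatorname{Re}\Psi\le\varphi\text{ on }\operatorname{supp}a.$$

*Proof.* Take normal coordinates $(x_1,x_2,x')$ at $x_0$ such that $d\varphi(x_0)+i\xi=\lambda\,d\zeta$, where $\zeta=x_1+ix_2$ and $\lambda>0$. On $\{x'=0\}$, the quadratic Taylor term of $\varphi$ has the form $\alpha|\zeta|^2+\operatorname{Re}(\beta\zeta^2)$. Pseudoconvexity gives $\alpha>0$. Start with
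$$\Psi=\varphi(x_0)+\lambda\zeta+\beta\zeta^2-K|x'|^2.$$
For large $K$ there is $c_0>0$ with $\operatorname{Re}\Psi\le\varphi-c_0|x|^2$ near $0$. Such a bound survives the addition of terms of order at least three. Also $\langle d\Psi,d\Psi\rangle=O(|x|^2)$, where the product is complex bilinear.

Adding a homogeneous polynomial $\Psi_k$ of degree $k\ge3$ changes the part of degree $k-1$ of $\langle d\Psi,d\Psi\rangle$ by $4\lambda\,\partial_{\bar\zeta}\Psi_k$. It leaves lower degrees unchanged. Since $\partial_{\bar\zeta}$ is onto on polynomials, induction and Borel's lemma make $\langle d\Psi,d\Psi\rangle$ vanish to infinite order at $0$.

Put $L=2\langle d\Psi,d\,\cdot\,\rangle+\Delta_g\Psi$. In the same way, solve $La_0=0$ with $a_0(0)=1$, and $La_k=Pa_{k-1}$ for $1\le k\le n$, to infinite order at $0$. Take all $a_k$ with small support. With $A=\sum_{k=0}^n\tau^{-k}a_k$,
$$H:=P(Ae^{\tau\Psi})=e^{\tau\Psi}\big(-\tau^2\langle d\Psi,d\Psi\rangle A-\tau LA+PA\big)=O(\tau^{-n}e^{\tau\varphi}).$$
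Here we used that $|x|^me^{-c_0\tau|x|^2}=O(\tau^{-m/2})$ for every $m$.

Take $R$ from Lemma 5, and put $\phi_\tau=H-PR$ and $a=a_0$. Then $G_N\phi_\tau=Ae^{\tau\Psi}-R$, which has the stated form. ∎

### 6.4. End of the proof

Take the weights of Lemma 4, and let $x_0$ be a Lebesgue point of $F$ close to $x_*$. Fix a cutoff $\chi_0$, independent of $x_0$, that equals $1$ near $x_*$ and is supported where the weights are smooth. In coordinates, replace $\varphi_1$ by
$$\varphi_1-\Sigma(x_0)-\chi_0(x)\,d\Sigma(x_0)\cdot(x-x_0).$$
This change tends to $0$ in $C^2$ as $x_0\to x_*$, so $\varphi_1$ remains a weight.

The new sum $\Sigma$ and its differential vanish at $x_0$. It is uniformly concave on a fixed small ball about $x_*$, and negative on the rest of $N\setminus\omega$. Hence, for some $c_1>0$,
$$\Sigma(x)\le-c_1\,d(x,x_0)^2\quad\text{on }N\setminus\omega. \tag{13}$$

Put $\eta_j=d\varphi_j(x_0)$, so that $\sum_j\eta_j=0$. We need covectors $\xi_j\perp\eta_j$ with $|\xi_j|=|\eta_j|$ and $\sum_j\xi_j=0$. When $x_0=x_*$, the $\eta_j$ are, up to a common factor and in a suitable orthonormal frame,
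$$(1,1,1),\quad(1,-1,-1),\quad(-1,1,-1),\quad(-1,-1,1).$$
A solution is then
$$\xi_1=-\xi_2=\sqrt{3/2}\,(0,1,-1),\qquad \xi_3=-\xi_4=\sqrt{3/2}\,(0,1,1).$$

At this solution, the map $(\xi_j)\mapsto\sum_j\xi_j$ on the product of the four constraint spheres is a submersion. Indeed, a vector orthogonal to the range of its differential lies in all four planes $\operatorname{span}(\eta_j,\xi_j)$. The first two planes meet in $\mathbb R\xi_1$ and the last two in $\mathbb R\xi_3$, so the vector is zero. The implicit function theorem now gives the $\xi_j$ for all $x_0$ near $x_*$.

Apply Lemma 6 to each pair $(\varphi_j,\xi_j)$. Let $\Theta$ be the sum of the four phases and $a$ the product of the four amplitudes. Then $a(x_0)=1$, $\Theta(x_0)=0$, $d\Theta(x_0)=0$, and $\operatorname{Re}\Theta\le\Sigma$ on $\operatorname{supp}a$. Since $B\subset\Omega$ and $F=0$ on $B$, equations (9) and (13) give
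$$0=\tau^{n/2}\int_NF\,a\,e^{\tau\Theta}+O(\tau^{-1})\cdot\tau^{n/2}\int_N|F|\,e^{-c_1\tau\,d(x,x_0)^2}.$$
Because $x_0$ is a Lebesgue point, the second term tends to $0$. In normal coordinates, the first term tends to
$$F(x_0)\int_{\mathbb R^n}e^{\frac12\Theta''(x_0)y\cdot y}\,dy.$$
The real part of $\Theta''(x_0)$ is negative definite. So the Gaussian integral equals $(2\pi)^{n/2}\det(-\Theta''(x_0))^{-1/2}$, which is nonzero [11, §3.4]. Hence $F(x_0)=0$.

Thus $F=0$ almost everywhere near $x_*$, which contradicts $x_*\in\operatorname{supp}F$. This proves Theorem C and completes the proofs of Theorems A and B. ∎
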